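\documentclass[preprint,3p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:ess}}
\newtheorem*{thmB}{Theorem~\ref{thm:main}}
\newtheorem*{thmC}{Theorem~\ref{thm:sc}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\clos}{clos}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\begin{frontmatter}
\title{The spectral type of harmonic layer potential operators on domains with edges and conical points}
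\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectral type of the adjoint Neumann--Poincar\'e operator on the energy space of a closed surface in $\R^3$ with conical points and edges. No symmetry is assumed. The essential spectrum is an interval, determined by the tangent cones. Suppose that the surface approaches these cones at a H\"older rate and that the opening angle is constant along each edge. We prove that there is then no singular continuous spectrum, and we compute the absolutely continuous spectrum with its multiplicity. The polarizability tensor continues meromorphically through the spectrum, outside a closed countable set. The result applies to every Lipschitz polyhedron, including the cube. It also applies to surfaces of revolution with a conical point and a $C^{1,\beta}$ generating curve, $\beta>0$, which proves a conjecture of Helsing and Perfekt. It fails for $\beta=0$: we construct a surface of revolution, generated by a $C^1$-curve, whose spectrum is purely singular continuous in an interval.
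\end{abstract}
\end{frontmatter}

\section{Introduction}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with connected boundary $\Gamma$, surface measure $d\sigma$ and outward unit normal $\nu$. This paper concerns the fine structure of the spectrum of
$$K^\Gamma f(x)=\frac1{2\pi}\int_\Gamma\frac{\langle x-y,\nu_x\rangle}{|x-y|^3}f(y)\,d\sigma(y),\qquad x\in\Gamma,$$
the adjoint of the Neumann--Poincar\'e operator. We let it act on the energy space $\E\simeq H^{-1/2}(\Gamma)$, with scalar product $\langle S^\Gamma f,g\rangle_{L^2(\Gamma)}$, where $S^\Gamma$ is the single layer potential with kernel $(2\pi|x-y|)^{-1}$. On this space $K^\Gamma$ is self-adjoint.

The operator governs the transmission problem
$$\dive\big((s-z)\nabla U\big)=0,\qquad s=-1\text{ in }\Omega,\quad s=1\text{ in }\R^3\setminus\Omega,$$
for an inclusion of relative permittivity $\epsilon=(z+1)/(z-1)$. For $\im z\ne0$ and $\mathbf e\in\R^3$ there is a solution for which $U-\mathbf e\cdot x$ has finite energy, and the polarizability tensor $\Pi(z)$ is defined by
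$$\Pi(z)\mathbf e=\frac{\epsilon-1}{|\Omega|}\int_\Omega\nabla U\,dx.$$
Its entries are Cauchy transforms of spectral measures of $K^\Gamma$ \cite{HP13}. Their behavior for real permittivities therefore depends on the spectral type of $K^\Gamma$.

For plane curves with corners, the essential spectrum was found in \cite{PP17,BZ19}. Perfekt \cite{Per21} proved a limiting absorption principle for piecewise $C^3$-curves and deduced that they have no singular continuous spectrum. In three dimensions, our point of departure is a theorem of Helsing and Perfekt.

\begin{thm}[{\cite[Theorem~6.3]{HP18}}]\label{thm:HP}
Let $\Gamma$ be a surface of revolution with one conical point, generated by a $C^5$-curve. Then $\sigma_\ess(K^\Gamma,\E)$ is the interval $\bigcup_{n\in\mathbb Z}\{F_n(\xi):-\infty\le\xi\le\infty\}$, where the $F_n$ are explicit quotients of Legendre functions, depending only on the opening angle.
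\end{thm}

They conjectured that these surfaces have no singular continuous spectrum \cite[Sections~2.2 and~7.1]{HP18}. Li, Perfekt and Shipman \cite{LPS22} showed that there can be infinitely many embedded eigenvalues. The infinite wedge was studied in \cite{Per19}, and de Le\'on-Contreras and Perfekt \cite{LP23} described the essential spectrum of Lipschitz polyhedra. For an exactly conical tip with smooth base, Bonnet-Ben Dhia, Chesnel and Rihani \cite{BCR22,BCR23} gave a Fredholm criterion and radiation conditions, and studied limiting absorption at a fixed permittivity. As far as we know, the spectral type has not been determined for any bounded surface in $\R^3$ with an edge or a conical point.

We will determine it for a class of surfaces which contains those of Theorem~\ref{thm:HP} and all Lipschitz polyhedra. Let $A_\vartheta\subset\R^2$ be a sector of angle $\vartheta\in(0,2\pi)$, let $W_\vartheta=A_\vartheta\times\R$, and for $\omega\subset S^{m-1}$ let $C_\omega=\{r\hat y:r>0,\ \hat y\in\omega\}$. An open subset $D$ of a Riemannian manifold is \emph{tangent} at $x$ to a cone $C\subset\R^m$ if there is a bi-Lipschitz chart $\Phi$, from a ball $B$ centered at $0$ onto a neighborhood of $x$, such that
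$$\Phi(0)=x,\qquad \Phi^{-1}(D)=C\cap B,\qquad \lim_{r\to0}\esssup_{|y|<r}|g(y)-I|=0,$$
where $g$ is the metric pulled back by $\Phi$. A \emph{base} is an open set $\omega\subset S^2$, with non-empty boundary, which is tangent to a sector at each boundary point, the angle being $\pi$ except at finitely many \emph{corners}.

\begin{defin}
$\Gamma$ is \emph{piecewise conical} if there is a finite set of vertices $V=\{x_1,\dots,x_J\}\subset\Gamma$ such that $\Omega$ is tangent at $x_j$ to the cone $C_j=C_{\omega_j}$ over a base $\omega_j$, and at every $x\in\Gamma\setminus V$ to a wedge $W_{\vartheta(x)}$. We put
$$b=\sup_{x\in\Gamma\setminus V}|1-\vartheta(x)/\pi|.$$
We consider two further conditions, in which $\beta>0$.
\begin{itemize}
\item[(V)] The charts at the vertices satisfy $|g(y)-I|\lesssim|y|^\beta$.
\item[(E)] The angle $\vartheta(x)$ takes finitely many values, and $\Sigma=V\cup\{x:\vartheta(x)\neq\pi\}$ is closed. The chart at each $x\in\Sigma$ satisfies $\Phi^{-1}(\Sigma)=\Sigma_C\cap B$ and $|g(y)-I|\lesssim\dist(y,\Sigma_C)^\beta$. Here $\Sigma_C$ is the edge if $C$ is a wedge, and consists of the apex and the rays through the corners of $\omega_j$ if $C=C_j$. The charts at the corners of $\omega_j$ satisfy $|g(y)-I|\lesssim|y|^\beta$.
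\end{itemize}
\end{defin}

Condition (E) implies (V), and the two agree when there are no edges. Condition (E) holds for every Lipschitz polyhedron. It holds if $\Gamma$ is $C^1$ except at finitely many points, near which it is the image under a $C^{1,\beta}$-diffeomorphism of a cone over an arbitrary $C^1$-curve. It also holds for Lipschitz surfaces of revolution generated by piecewise $C^{1,\beta}$-curves, such as cylinders, lenses and the surfaces of Theorem~\ref{thm:HP}. For these, charts are obtained by straightening the curve in polar coordinates, as in \eqref{eq:Phih} below. Condition (V) is preserved by $C^{1,\beta}$-diffeomorphisms, and so it allows curvilinear polyhedra with varying angles.

For a base $\omega$ and $\xi\in\R$, let $s=-1$ on $\omega$ and $s=1$ elsewhere, and let $T_\omega(\xi)$ be the self-adjoint operator on $H^1(S^2)$, normed by the denominator below, with Rayleigh quotient
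$$\frac{\int_{S^2}s\,\big(|\nabla\phi|^2+(\xi^2+\frac14)|\phi|^2\big)}{\int_{S^2}\big(|\nabla\phi|^2+(\xi^2+\frac14)|\phi|^2\big)}.$$
When $\omega$ is a spherical cap, its eigenvalues in $(-1,1)$ are the numbers $F_n(\xi)$. Our first statement extends Theorem~\ref{thm:HP}, and the description in \cite{LP23}, to curved faces and edges.

\begin{thmA}
If $\Gamma$ is piecewise conical, then $\sigma_\ess(K^\Gamma,\E)$ is an interval, namely
$$\sigma_\ess(K^\Gamma,\E)=[-b,b]\cup\bigcup_{j=1}^J\clos\bigcup_{\xi>0}\big(\sigma(T_{\omega_j}(\xi))\cap(-1,1)\big).$$
\end{thmA}

The main result of the paper is the following.

\begin{thmB}
Let $\Gamma$ be piecewise conical. Assume either \textup{(E)}, and let $\Lambda=(-1,1)$, or \textup{(V)}, and let $\Lambda=\{\lambda:b<|\lambda|<1\}$. There is a countable, relatively closed set $\mathcal T\subset\Lambda$ such that the following hold.
\begin{itemize}
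\item[\textup{(a)}] $K^\Gamma$ has no singular continuous spectrum in $\Lambda$, and $\sigma_\ac\cap\Lambda=\sigma_\ess\cap\Lambda$ unless $\sigma_\ess=\{0\}$.
\item[\textup{(b)}] The eigenvalues in $\Lambda\setminus\mathcal T$ have finite multiplicity and do not accumulate in $\Lambda\setminus\mathcal T$.
\item[\textup{(c)}] $\Pi(z)$ continues meromorphically from the upper half-plane through $\Lambda\setminus\mathcal T$.
\item[\textup{(d)}] For almost every $\lambda\in\Lambda$, the multiplicity of the absolutely continuous spectrum is infinite if $|\lambda|<b$, and equal to the finite number $\sum_{j}\sum_{\xi>0}\dim\ker(T_{\omega_j}(\xi)-\lambda)$ if $|\lambda|>b$.
\end{itemize}
\end{thmB}

Under (E) there is thus no singular continuous spectrum at all. This proves the conjecture of \cite{HP18}, with $C^{1,\beta}$ in place of $C^5$ and without symmetry. For the surfaces of Theorem~\ref{thm:HP}, the multiplicity at $\lambda$ is the number of pairs $(n,\xi)$ with $\xi>0$ and $F_n(\xi)=\lambda$. The theorem also shows that the spectral measures of the cube, computed in \cite{HP13}, consist of atoms and a density which is real analytic off a closed countable set.

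The H\"older condition cannot be omitted, even in the rotationally symmetric case.

\begin{thmC}
Let $0<\alpha<\pi/2$. There is a closed surface of revolution $\Gamma$, generated by a $C^1$-curve and smooth except at one conical point of opening angle $2\alpha$, such that $K^\Gamma$ has purely singular continuous spectrum in a non-degenerate interval $I\subset\sigma_\ess(K^\Gamma,\E)$.
\end{thmC}

We know of no earlier rigorous example of a Neumann--Poincar\'e operator with singular continuous spectrum. One natural case remains open: for edges whose angle varies, we do not determine the spectral type inside $[-b,b]$. We also do not treat the spectrum on $L^2(\Gamma)$, the other subject of \cite{HP18}.

The paper is organized as follows. Section~\ref{sec:prelim} sets up the variational form of $K^\Gamma$ and the weighted spaces in which its resolvent will be continued. That meromorphic continuation rules out singular continuous spectrum is the strategy of \cite{Per21} in the plane. To deal with edges which meet at vertices, we carry out the continuation by induction on the dimension, along the chain
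$$\text{arc}\ \to\ \text{sector}\ \to\ \text{base}\ \to\ \text{cone}\ \to\ \text{domain}.$$
Section~\ref{sec:cone} passes from a subset of a sphere to the cone over it. We add a zeroth order term to the equation and use the Kontorovich--Lebedev transform, a classical tool for dielectric wedges \cite{DM72}. Thresholds arise here as they do for analytically fibered operators \cite{GN98}. Section~\ref{sec:perturb} passes from tangent cones to a compact manifold, taking the zeroth order term large, in the manner of \cite{AV64}.

Theorems~\ref{thm:ess} and \ref{thm:main} are proved in Sections~\ref{sec:ess} and \ref{sec:ac}, and Theorem~\ref{thm:sc} in Section~\ref{sec:sc}. The last proof uses Simon's category method \cite{Sim95}, Agmon's argument for the decay of embedded eigenfunctions \cite{Agm75}, and the idea of covering an interval by gaps of periodic perturbations, familiar from \cite{Avi09}.

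\subsubsection*{Notation} The relation $A\lesssim B$ means that $A\le cB$ for a constant $c$, and $A\simeq B$ that also $B\lesssim A$. The space of bounded antilinear functionals on $\X$ is denoted $\X^*$, and $\langle u,f\rangle=\overline{\langle f,u\rangle}$ for $f\in\X^*$, $u\in\X$. Cut-off functions are real-valued.

\section{Background and definitions}\label{sec:prelim}
\subsection{The variational operator}
Let $X$ be $\R^m$ or a compact Riemannian manifold of dimension $m\le3$. For an open set $D\subset X$, let $s=-1$ on $D$ and $s=1$ elsewhere. For $\kappa>0$, write $\nabla_\kappa u=(\nabla u,\kappa u)$, give $H^1(X)$ the norm $\|u\|=\|\nabla_\kappa u\|_{L^2}$, and define $P^D_\kappa(z)\colon H^1\to H^{-1}=(H^1)^*$ by
$$\langle P^D_\kappa(z)u,v\rangle=\int_X(s-z)\,\nabla_\kappa u\cdot\overline{\nabla_\kappa v}.$$
Then $P_\kappa^D(z)=\I(T_\kappa^D-z)$, where $\I$ is the Riesz map and $T^D_\kappa$ is a self-adjoint contraction. For $\im z>0$, the inverse $R^D_\kappa(z)=P^D_\kappa(z)^{-1}$ satisfies
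\begin{equation}\label{eq:cauchy}
\langle R^D_\kappa(z)f,f\rangle=\int\frac{d\mu_f(\lambda)}{\lambda-z},\qquad \im\langle R^D_\kappa(z)f,f\rangle=\im z\,\|R^D_\kappa(z)f\|^2,
\end{equation}
where $\mu_f$ is the spectral measure of the vector $\I^{-1}f$. On $\R^3$ we also allow $\kappa=0$, replacing $H^1$ by the completion $\dot H^1$ of $C_c^\infty$ in the Dirichlet norm. For $D=\Omega$ and $\kappa=0$ we simply write $T$, $P$ and $R$.

The space $\dot H^1(\R^3)$ is the orthogonal sum of $S^\Gamma\E$, the functions vanishing in $\Omega$, and the functions vanishing outside $\Omega$. By Green's formula and the jump relations,
$$\int\nabla S^\Gamma f\cdot\overline{\nabla S^\Gamma g}=2\langle f,g\rangle_\E,\qquad \int s\,\nabla S^\Gamma f\cdot\overline{\nabla S^\Gamma g}=2\langle K^\Gamma f,g\rangle_\E,$$
see \cite{KPS07,PP14}. Hence $T$ is unitarily equivalent to $K^\Gamma\oplus I\oplus(-I)$. Since $K^\Gamma\pm I$ are Fredholm on $\E$ \cite{SW01}, it suffices to study $T$ in $(-1,1)$.

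It is convenient to compactify $\R^3$. Take a smooth $\phi>0$ which equals $1$ near $\overline\Omega$ and $(1+|x|^2)^{-1/2}$ for large $|x|$. Then $M=\R^3\cup\{\infty\}$, with metric $\phi^4dx^2$, is a compact Riemannian manifold, and $q=-\phi^{-5}\Delta\phi$ is smooth on $M$. If $u=\phi v\in C_c^\infty(\R^3)$ and $a$ is $1$ or $s$, integration by parts gives
$$\int_{\R^3}a|\nabla u|^2dx=\int_Ma\,(|\nabla v|^2+q|v|^2).$$
Since also $\|v\|_{L^6(M)}=\|u\|_{L^6(\R^3)}$, Sobolev's inequality shows that $u\mapsto v$ identifies $\dot H^1(\R^3)$ with $H^1(M)$, with equivalent norms. Under this identification
\begin{equation}\label{eq:compactify}
P(z)=P^\Omega_\kappa(z)+(s-z)(q-\kappa^2)\qquad\text{on }M.
\end{equation}

\subsection{Weighted spaces}
Fix any $\delta$ with $0<\delta\le1/12$ and $2\delta<\beta$. A \emph{weight} on $X$ is a measurable function with $0<w\le1$ almost everywhere and $w^{-1}\in L^1_{\rm loc}$. For a cone in $\R^m$ we also require that $w(\kappa y)\ge w(y)$ for $\kappa\ge1$. Let $\X_\kappa$ be the completion of $H^1(X)$ in the norm $\|w^\delta\nabla_\kappa u\|_{L^2}$. We omit $\kappa$ when its value is fixed. The inclusions $H^1\subset\X$ and $\X^*\subset H^{-1}$ are continuous and dense.

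\begin{lem}\label{lem:embed}
Let $Y$ be a ball in $X=\R^m$, or let $Y=X$ be compact. Then
$$\|w^{-\delta}u\|_{L^2(Y)}\lesssim\kappa^{-1/2}\|u\|_{\X_\kappa},\qquad\kappa\ge1,$$
and $u\mapsto w^{-\delta}u$ is compact from $\X$ to $L^2(Y)$.
\end{lem}
\begin{proof}
Since $w^{-\delta}\in L^{12}(Y)$, H\"older's inequality gives $\|\nabla_\kappa u\|_{L^{12/7}(Y)}\lesssim\|u\|_{\X_\kappa}$ and $\|w^{-\delta}u\|_{L^2(Y)}\lesssim\|u\|_{L^{12/5}(Y)}$. As $m(\frac7{12}-\frac5{12})\le\frac12$, we have the Gagliardo--Nirenberg inequality
$$\|u\|_{L^{12/5}(Y)}\lesssim\|u\|_{W^{1,12/7}(Y)}^{1/2}\|u\|_{L^{12/7}(Y)}^{1/2}.$$
The estimate follows, and compactness follows from Rellich's theorem.
\end{proof}

In particular, on a compact manifold, multiplication by a bounded function is compact from $\X$ to $\X^*$.

\subsection{Analytic continuation}
\begin{defin}
We say that $R^D_\kappa$ \emph{continues} at $\lambda\in\R$ if $z\mapsto R_\kappa^D(z)\in\mathcal B(\X_\kappa^*,\X_\kappa)$ extends holomorphically from the upper half-plane to a disc around $\lambda$. It \emph{continues uniformly} if this holds for all sufficiently large $\kappa$, with a common disc and a common bound for the norm.
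\end{defin}

For the weight $w=1$, continuation at $\lambda$ just means that $\lambda\notin\sigma(T^D_\kappa)$. The next lemma is standard, and applies equally to $R$ and $T$.

\begin{lem}\label{lem:spec}
Suppose that $R^D_\kappa$ continues at each point of an open set $\Lambda_0$. Then the spectrum of $T_\kappa^D$ is purely absolutely continuous in $\Lambda_0$. Its multiplicity at almost every $\lambda\in\Lambda_0$ is the rank of the quadratic form
$$\mathfrak q_\lambda(f)=\im\langle R^D_\kappa(\lambda+i0)f,f\rangle,\qquad f\in\X^*.$$
\end{lem}
\begin{proof}
By \eqref{eq:cauchy} and Stieltjes inversion, $d\mu_f=\pi^{-1}\mathfrak q_\lambda(f)\,d\lambda$ in $\Lambda_0$ for $f$ in the dense set $\X^*$. Represent this part of $T_\kappa^D$ as multiplication by $\lambda$ in a direct integral, and let $f$ run through a countable dense subset of $\X^*$. For almost every $\lambda$, the fibers of the vectors $\I^{-1}f$ span a dense subspace, and their Gram matrix is that of $\pi^{-1}\mathfrak q_\lambda$.
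\end{proof}

\begin{lem}\label{lem:contour}
Let $U$ be a disc centered at $\lambda_0\in\R$, and $O\subset\C$ a connected neighborhood of $[0,N]$. Let $d$ and $H$ be holomorphic on $U\times O$, with values in $\C$ and in a Banach space, and suppose that $d(z,N)\ne0$ on $U$. Suppose, for $\im z>0$, that $d(z,\cdot)$ has no zeros in $(0,N]$ and that $H(z,\cdot)/d(z,\cdot)$ is bounded there. Then
$$z\mapsto\int_0^N\frac{H(z,\xi)}{d(z,\xi)}\,d\xi$$
extends holomorphically from the upper half-plane through every real $\lambda\neq\lambda_0$ sufficiently close to $\lambda_0$.
\end{lem}
\begin{proof}
Write $d=\xi^kd_1$ with $d_1(\cdot,0)\not\equiv0$. By boundedness, $H(z,\cdot)$ vanishes to order $k$ at $0$ when $\im z>0$, and hence for all $z$. After cancelling $\xi^k$, we may assume that $d(z,0)\ne0$ in a punctured neighborhood of $\lambda_0$.

The function $d(\lambda_0,\cdot)$ has finitely many zeros in $[0,N]$. Near each of them, the zero set of $d$ is that of a Weierstrass polynomial in $\xi$ without repeated factors. Its discriminant does not vanish in a punctured neighborhood of $\lambda_0$. Hence, if $\lambda\ne\lambda_0$ is real and close to $\lambda_0$, and $z$ lies in a small disc around $\lambda$, the zeros of $d(z,\cdot)$ near $[0,N]$ are given by distinct holomorphic functions $\xi_i(z)$.

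Suppose that $\xi_i(\lambda)\in[0,N]$. Then $0<\xi_i(\lambda)<N$. For $z$ in the upper half of the disc, $\xi_i(z)$ is not real, so by connectedness it stays in one open half-plane. Indent the path of integration by a small semicircle around $\xi_i(\lambda)$ in the opposite half-plane. For $z$ near $\lambda$ with $\im z>0$ this does not change the integral. The new path avoids the zeros of $d(z,\cdot)$ for all $z$ near $\lambda$.
\end{proof}

\section{Analysis on straight cones}\label{sec:cone}
\subsection{Spectral resolution}
Let $m\in\{2,3\}$, let $\omega$ be an open subset of $S=S^{m-1}$, and let $C=C_\omega$. Put $c=(m-2)/2$ and $\kappa(\xi)=(\xi^2+c^2)^{1/2}$, so that $T^\omega_{\kappa(\xi)}=T_\omega(\xi)$ when $m=3$. Write $u(r\hat y)=r^{-c}v(r,\hat y)$. If $u\in C_c^\infty(\R^m\setminus\{0\})$ and $a$ is a bounded function of $\hat y$ alone, integration by parts in $r$ gives
$$\int_{\R^m}a|\nabla_\kappa u|^2\,dy=\int_0^\infty\!\!\int_Sa\,\big(|r\partial_rv|^2+\kappa^2r^2|v|^2+c^2|v|^2+|\nabla_Sv|^2\big)\,d\hat y\,\frac{dr}r.$$
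For $\kappa=1$, the first two terms give the form of $-(r\partial_r)^2+r^2$ on $L^2(dr/r)$. The Kontorovich--Lebedev transform
$$\hat v(\xi)=\int_0^\infty\mathsf K_{i\xi}(r)v(r)\,\frac{dr}r,\qquad v(r)=\int_0^\infty\mathsf K_{i\xi}(r)\hat v(\xi)\,d\varrho(\xi),\qquad d\varrho=\frac2{\pi^2}\,\xi\sinh(\pi\xi)\,d\xi,$$
where $\mathsf K$ is the Macdonald function, is unitary from $L^2(dr/r)$ onto $L^2(d\varrho)$ \cite{Yak96}. It turns this operator into multiplication by $\xi^2$. Therefore
\begin{equation}\label{eq:KL}
\int_{\R^m}a|\nabla_1u|^2\,dy=\int_0^\infty\!\!\int_Sa\,|\nabla_{\kappa(\xi)}\hat v(\xi)|^2\,d\hat y\,d\varrho(\xi).
\end{equation}
Functions supported away from $0$ are dense in $H^1(\R^m)$, and $C_c^\infty(0,\infty)$ is a form core for the radial operator. So \eqref{eq:KL} holds on $H^1(\R^m)$, and $u\mapsto\hat v$ is unitary onto the direct integral of the spaces $H^1(S)$ with parameter $\kappa(\xi)$.

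\begin{lem}\label{lem:fiber}
$T^C_1$ is unitarily equivalent to $\int_{(0,\infty)}^\oplus T^\omega_{\kappa(\xi)}\,d\xi$, and
$$\sigma(T_1^C)=\clos\bigcup_{\xi>0}\sigma(T^\omega_{\kappa(\xi)}).$$
If $m=3$, this set is also $\sigma(T_0^C)$. If $C$ is $A_\vartheta$ or $W_\vartheta$, its part in $(-1,1)$ is $\{\lambda:|\lambda|\le|1-\vartheta/\pi|\}$. For $C=A_\vartheta$ and $\vartheta\ne\pi$, the spectrum in this interval is absolutely continuous.
\end{lem}
\begin{proof}
Take $a=s$ in \eqref{eq:KL}, and note that the fibers are norm continuous in $\xi>0$. For $\kappa=0$, the Fourier transform in $\log r$ yields the same fibers.

If $\omega$ is an arc of length $\vartheta$, the spectrum of $T^\omega_\xi$ in $(-1,1)$ comes from the two-dimensional space of continuous functions with $\phi''=\xi^2\phi$ off $\partial\omega$. The even and odd solutions give the eigenvalues $\pm\sinh((\pi-\vartheta)\xi)/\sinh(\pi\xi)$. For $\vartheta\neq\pi$, their modulus decreases strictly from $|1-\vartheta/\pi|$ to $0$. For the wedge, the Fourier transform along the edge gives the fibers $T^{A_\vartheta}_{\kappa}$, $\kappa=\sqrt{1+k^2}$, $k\in\R$. These are equivalent to $T_1^{A_\vartheta}$ by dilation.
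\end{proof}

For a half-line $C\subset\R$, the same decomposition, with the single function $e^{-|y|}$, gives $\sigma(T_1^C)=\{-1,0,1\}$.

\subsection{Continuation of the resolvent}
\begin{lem}\label{lem:scale}
If $C$ is a cone and $R_1^C$ continues at $\lambda$, then $R^C_\kappa$ continues uniformly at $\lambda$, for $\kappa\geq1$. If $C=A_\vartheta$, then $R_1^{W_\vartheta}$ also continues at $\lambda$, for the weight $w(y_1,y_2)$.
\end{lem}
\begin{proof}
A dilation transforms $R_\kappa^C$ with weight $w$ into $R_1^C$ with weight $w(\cdot/\kappa)\le w$. Decreasing the weight does not increase the norm in $\mathcal B(\X^*,\X)$. This proves the first claim. For the second, take the Fourier transform along the edge. A direct integral of uniformly bounded holomorphic families is holomorphic.
\end{proof}

The following is the first of the two steps of our induction.

\begin{prop}\label{prop:cone}
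Let $w_\omega$ be a weight on $S$, and give $C=C_\omega$ the weight $w_C(r\hat y)=\min(1,r)\,w_\omega(\hat y)$. If $R^\omega_\kappa$ continues uniformly at $\lambda_0$, then $R_1^C$ continues at every real $\lambda\ne\lambda_0$ sufficiently close to $\lambda_0$.
\end{prop}
\begin{proof}
Choose $N\geq1$ and a disc $U$ around $\lambda_0$ on which $R^\omega_{\kappa(\xi)}$ continues, with a common bound, for all $\xi\ge N$. We split the inverse transform at $N$.

Since $w_C\le w_\omega$, identity \eqref{eq:KL} with $a=w_\omega^{2\delta}$ shows that the inverse of $u\mapsto\hat v$ extends to a contraction
$$\J_N\colon\int_{(N,\infty)}^\oplus\X_{\kappa(\xi)}(S)\,d\varrho(\xi)\to\X(\R^m).$$
For the remaining part, let $\J(\xi)\phi=r^{-c}\mathsf K_{i\xi}(r)\phi(\hat y)$. Locally uniformly in $\xi\in\C$, the function $|\mathsf K_{i\xi}(r)|+|r\mathsf K_{i\xi}'(r)|$ decays exponentially at infinity and is $O(r^{-|\im\xi|}|\log r|)$ at $0$. Because of the factor $\min(1,r)$ in the weight, $\J(\xi)\colon\X(S)\to\X(\R^m)$ is bounded and holomorphic for $|\im\xi|<\delta$. For $\im z>0$ we have, as operators from $\X^*$ to $\X$,
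\begin{equation}\label{eq:split}
R_1^C(z)=\J_N\Big(\int^\oplus_{(N,\infty)}R^\omega_{\kappa(\xi)}(z)\,d\varrho\Big)\J_N^*+\int_0^N\J(\xi)R^\omega_{\kappa(\xi)}(z)\J(\bar\xi)^*\,d\varrho(\xi).
\end{equation}
The last integrand, including the density of $\varrho$, is bounded on $(0,N]$. Indeed, in a fixed norm on $H^1(S)$ we have $\|R^\omega_{\kappa(\xi)}(z)\|\lesssim\xi^{-2}/\im z$, while $d\varrho/d\xi=O(\xi^2)$.

The first term of \eqref{eq:split} is holomorphic on $U$. To treat the second, put $\tau=\xi^2-N^2$ and $B(z)=(s-z)R^\omega_{\kappa(N)}(z)$. By Lemma~\ref{lem:embed}, $B$ is a holomorphic family of compact operators on $\X(S)^*$, defined on $U$. Let $\im z>0$ and $\xi>0$. If $f+\tau B(z)f=0$, then $R^\omega_{\kappa(N)}(z)f\in H^1(S)$ lies in the kernel of $P^\omega_{\kappa(\xi)}(z)$, so $f=0$. Hence $I+\tau B(z)$ is invertible, and
$$R^\omega_{\kappa(\xi)}(z)=R^\omega_{\kappa(N)}(z)(I+\tau B(z))^{-1}.$$

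Let $O$ be a bounded connected neighborhood of $[0,N]$ in the strip $|\im\xi|<\delta$. After shrinking $U$, there is an operator $B_0$ of finite rank such that $\|\tau(B(z)-B_0)\|\le1/2$ on $U\times O$. Define
$$d(z,\xi)=\det\Big(I+\tau B_0\big(I+\tau(B(z)-B_0)\big)^{-1}\Big).$$
Then $d(z,N)=1$, and $d$ vanishes precisely where $I+\tau B(z)$ is not invertible. By Cramer's rule, $d\cdot(I+\tau B(z))^{-1}$ is holomorphic on $U\times O$. So Lemma~\ref{lem:contour} applies to the second term of \eqref{eq:split}.
\end{proof}

\section{Perturbation of straight cones}\label{sec:perturb}
The second step of the induction assembles the tangent cones. At points off $\partial D$ the tangent cone is $\emptyset$ or $\R^m$, with weight $1$, and its resolvent continues at every $\lambda\ne\pm1$.

\begin{prop}\label{prop:glue}
Let $X$ be compact, with weight $w$, let $D\subset X$ be open, and let $\lambda\in(-1,1)$. Suppose that $D$ is tangent at each $x\in X$ to a cone $C$, with a weight $w_C$, such that $R_1^C$ continues at $\lambda$ and
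\begin{equation}\label{eq:compat}
w\circ\Phi\simeq w_C\ \text{ near }0,\qquad\lim_{r\to0}\esssup_{|y|<r}w_C(y)^{-2\delta}|g(y)-I|=0.
\end{equation}
Then $R^D_\kappa$ continues uniformly at $\lambda$.
\end{prop}
\begin{proof}
In the chart at $x$, the form of $P^D_\kappa(z)$ has the matrix coefficient $G=\sqrt{\det g}\,\operatorname{diag}(g^{-1},1)$. For a small ball $B$ around $0$, define on $\R^m$
$$P^x(z)=P^C_\kappa(z)+Q(z),\qquad\langle Q(z)u,v\rangle=\int_B(s-z)(G-I)\nabla_\kappa u\cdot\overline{\nabla_\kappa v}\,dy.$$
For $\im z>0$, this operator is invertible from $H^1$ to $H^{-1}$. By \eqref{eq:compat}, the norm of $Q(z)\colon\X_\kappa\to\X_\kappa^*$ tends to zero as $B$ shrinks, uniformly in $\kappa$ and in $z$ near $\lambda$. By Lemma~\ref{lem:scale}, we may therefore fix $B$ so that
$$R^x(z)=P^x(z)^{-1}=R^C_\kappa(z)\big(I+Q(z)R^C_\kappa(z)\big)^{-1}$$
continues at $\lambda$, uniformly for $\kappa\ge1$.

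Cover $X$ by finitely many of the sets $\Phi(B)$, with corresponding inverses $R_i(z)$, and take subordinate smooth functions $\chi_i$ with $\sum\chi_i^2=1$. Identifying functions through the charts, put $\widetilde R(z)=\sum\chi_iR_i(z)\chi_i$. On a fixed disc around $\lambda$, this is holomorphic and bounded in $\mathcal B(\X_\kappa^*,\X_\kappa)$, uniformly for $\kappa\ge1$. For $\im z>0$,
$$P^D_\kappa(z)\widetilde R(z)=I+E(z),\qquad E(z)=\sum_i[P^D_\kappa(z),\chi_i]R_i(z)\chi_i,$$
where
\begin{equation}\label{eq:comm}
\langle[P^D_\kappa(z),\chi]u,v\rangle=\int(s-z)\big(u\,\nabla\chi\cdot\nabla\bar v-\bar v\,\nabla u\cdot\nabla\chi\big).
\end{equation}
By Lemma~\ref{lem:embed}, the right-hand side of \eqref{eq:comm} is bounded by a multiple of
$$\|w^{-\delta}u\|_{L^2}\|w^\delta\nabla v\|_{L^2}+\|w^\delta\nabla u\|_{L^2}\|w^{-\delta}v\|_{L^2}\lesssim\kappa^{-1/2}\|u\|_{\X_\kappa}\|v\|_{\X_\kappa},$$
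the $L^2$-norms being taken over the chart. Thus $E$ is holomorphic on the disc, with norm $O(\kappa^{-1/2})$ on $\X_\kappa^*$. For large $\kappa$, the required continuation is $\widetilde R(z)(I+E(z))^{-1}$.
\end{proof}

\section{The essential spectrum}\label{sec:ess}
From now on $\Gamma$ is piecewise conical. We first record two facts about its bases.

\begin{lem}\label{lem:base}
Let $\omega$ be one of the bases $\omega_j$.
\begin{itemize}
\item[\textup{(i)}] If $b<|\lambda|<1$, then $R^\omega_\kappa$ continues uniformly at $\lambda$ for the weight $1$, and $T^\omega_\kappa-\lambda$ is Fredholm for all $\kappa>0$.
\item[\textup{(ii)}] There is $\eta>0$ such that $\sigma(T^\omega_\kappa)\subset[-1+\eta,1-\eta]\cup\{\pm1\}$ for all $\kappa\ge1/2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\vartheta$ be the angle at a corner of $\omega$. The cone $C_j$ has volume density $\vartheta/2\pi$ at each point $y$ of the corresponding ray, and $\Omega$ has density $\vartheta(\Phi(y))/2\pi$ at $\Phi(y)$. Since $g\to I$, we get $\vartheta(\Phi(y))\to\vartheta$ as $y\to0$, so $|1-\vartheta/\pi|\le b$. Now (i) follows from Lemma~\ref{lem:fiber} and Proposition~\ref{prop:glue}, as a change of $\kappa$ perturbs $P^\omega_\kappa(\lambda)$ compactly.

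For (ii), note that $T^\omega_\kappa=\pm1$ on the functions vanishing on one side of $\partial\omega$. A function $u$ orthogonal to both of these spaces minimizes $\int|\nabla_\kappa u|^2$ on each side, given its trace. Reflection in bi-Lipschitz charts gives extension operators across $\partial\omega$ which are bounded on both $L^2$ and $H^1$. So the energies of $u$ on the two sides are comparable, uniformly for $\kappa\ge1/2$.
\end{proof}

\begin{thm}\label{thm:ess}
If $\Gamma$ is piecewise conical, then $\sigma_\ess(K^\Gamma,\E)$ is an interval, namely
\begin{equation}\label{eq:ess}
\sigma_\ess(K^\Gamma,\E)=[-b,b]\cup\bigcup_{j=1}^J\clos\bigcup_{\xi>0}\big(\sigma(T_{\omega_j}(\xi))\cap(-1,1)\big).
\end{equation}
\end{thm}
\begin{proof}
Suppose that $\lambda\in(-1,1)$ does not belong to the right-hand side. By Lemma~\ref{lem:fiber}, Proposition~\ref{prop:glue} applies on $M$ with all weights equal to $1$. Thus $P_\kappa^\Omega(\lambda)$ is invertible for large $\kappa$, and $P(\lambda)$ is Fredholm by \eqref{eq:compactify}.

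For the converse we use Weyl sequences, as in \cite{BZ19}. Let $C$ be the tangent cone at some $x\in\Gamma$, and let $\lambda\in\sigma(T_0^C)$. Given $\varepsilon>0$, take $u\in C_c^\infty(\R^3)$ with $\|u\|=1$ and $\|P_0^C(\lambda)u\|<\varepsilon$. Put $u_k=k^{1/2}u(k\,\cdot)$ and $\tilde u_k=u_k\circ\Phi^{-1}$. Then $\tilde u_k\to0$ weakly and $\|\tilde u_k\|\to1$. If $\chi$ is a cut-off function in the chart, equal to $1$ near $x$, then
$$\langle P(\lambda)\tilde u_k,v\rangle=\langle P_0^C(\lambda)u_k,(\chi v)\circ\Phi\rangle+o(1)\|v\|.$$
Hence $\limsup\|P(\lambda)\tilde u_k\|\lesssim\varepsilon$, and so $\lambda\in\sigma_\ess(T)$. Since the essential spectrum is closed, Lemma~\ref{lem:fiber} now gives \eqref{eq:ess}.

Finally, let $\lambda\in(b,1)$ lie outside \eqref{eq:ess}. We show that \eqref{eq:ess} has no point in $(\lambda,1)$. Let $\omega=\omega_j$, and take $\eta<1-\lambda$ as in Lemma~\ref{lem:base}. Both $\lambda$ and $1-\eta/2$ are in the resolvent set of $T_\omega(\xi)$ for every $\xi>0$. The Riesz projection for the interval between them is therefore norm continuous in $\xi$. By Lemma~\ref{lem:base}(i) and compactness of that interval, it vanishes for large $\xi$. Hence it vanishes for all $\xi$. The same argument applies in $(-1,-b)$, so \eqref{eq:ess} is an interval.
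\end{proof}

\section{The absolutely continuous spectrum and its multiplicity}\label{sec:ac}
We now choose the weights. In case (E), let
$$w=\min(1,\dist(\cdot,\Sigma))\ \text{ on }M,\qquad w_{\omega_j}=\min\big(1,\dist(\cdot,\text{corners of }\omega_j)\big)\ \text{ on }S^2,$$
with $w_{\omega_j}=1$ if there are no corners. Sectors and wedges with $\vartheta\ne\pi$ have the weight $\min(1,|(y_1,y_2)|)$, and those with $\vartheta=\pi$ the weight $1$. In case (V), let $w=\min(1,\dist(\cdot,V))$, and give all bases, sectors and wedges the weight $1$. In both cases $C_j$ has the weight $\min(1,r)w_{\omega_j}$. In case (E) this is comparable to $\dist(\cdot,\Sigma_{C_j})$ near $0$. Since $2\delta<\beta$, condition \eqref{eq:compat} holds at every point of $M$ and of $S^2$.

\begin{prop}\label{prop:mero}
There is a countable, relatively closed set $\mathcal T\subset\Lambda$ such that $R(z)\in\mathcal B(\X^*,\X)$ continues meromorphically from the upper half-plane through $\Lambda\setminus\mathcal T$, with residues of finite rank. Each $R_1^{C_j}$ continues at every point of $\Lambda\setminus\mathcal T$.
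\end{prop}
\begin{proof}
In this proof, call a subset of $\Lambda$ \emph{thin} if it is countable and relatively closed. If $Z$ is thin and $Z'$ has no accumulation point in $\Lambda\setminus Z$, then $Z\cup Z'$ is thin. So Proposition~\ref{prop:cone} says that if $R^\omega_\kappa$ continues uniformly outside a thin set, then $R_1^{C_\omega}$ continues outside a thin set.

Consider case (E). For an arc $\omega\subset S^1$, Proposition~\ref{prop:glue} with weight $1$ shows that $R^\omega_\kappa$ continues uniformly outside $\{0\}$. Hence the resolvent of each sector continues outside a thin set. By Lemma~\ref{lem:scale}, so does that of each wedge. For half-planes and half-spaces, with weight $1$, Lemma~\ref{lem:fiber} gives continuation outside $\{0\}$. By Proposition~\ref{prop:glue} on $S^2$, each $R_\kappa^{\omega_j}$ continues uniformly outside a thin set. Hence each $R_1^{C_j}$ continues outside a thin set. Only finitely many cones occur, and we let $\mathcal T$ be the union of their exceptional sets.

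In case (V), the resolvents of the wedges continue on all of $\Lambda$, by Lemma~\ref{lem:fiber}. Those of the bases continue uniformly on $\Lambda$, by Lemma~\ref{lem:base}(i). We let $\mathcal T$ be the union of the exceptional sets of the cones $C_j$.

Let $\lambda\in\Lambda\setminus\mathcal T$. By Proposition~\ref{prop:glue} on $M$, $R^\Omega_\kappa$ continues at $\lambda$ for some $\kappa$. The operators $B(z)=(s-z)(q-\kappa^2)R_\kappa^\Omega(z)$ are compact on $\X^*$ and holomorphic near $\lambda$. For $\im z>0$, \eqref{eq:compactify} shows that $I+B(z)$ is injective and that
$$R(z)=R^\Omega_\kappa(z)(I+B(z))^{-1}.$$
The analytic Fredholm theorem completes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be piecewise conical. Assume either \textup{(E)}, and let $\Lambda=(-1,1)$, or \textup{(V)}, and let $\Lambda=\{\lambda:b<|\lambda|<1\}$. There is a countable, relatively closed set $\mathcal T\subset\Lambda$ such that the following hold.
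\begin{itemize}
\item[\textup{(a)}] $K^\Gamma$ has no singular continuous spectrum in $\Lambda$, and $\sigma_\ac\cap\Lambda=\sigma_\ess\cap\Lambda$ unless $\sigma_\ess=\{0\}$.
\item[\textup{(b)}] The eigenvalues in $\Lambda\setminus\mathcal T$ have finite multiplicity and do not accumulate in $\Lambda\setminus\mathcal T$.
\item[\textup{(c)}] $\Pi(z)$ continues meromorphically from the upper half-plane through $\Lambda\setminus\mathcal T$.
\item[\textup{(d)}] For almost every $\lambda\in\Lambda$, the multiplicity of the absolutely continuous spectrum is infinite if $|\lambda|<b$, and equal to the finite number $\sum_{j}\sum_{\xi>0}\dim\ker(T_{\omega_j}(\xi)-\lambda)$ if $|\lambda|>b$.
\end{itemize}
\end{thm}
\begin{proof}
Let $Z$ be the union of $\mathcal T$ and the real poles of $R$. It is countable and relatively closed in $\Lambda$. By Lemma~\ref{lem:spec}, the spectrum is purely absolutely continuous in $\Lambda\setminus Z$. A continuous measure does not charge $Z$, so there is no singular continuous spectrum in $\Lambda$. If $\sigma_\ess\ne\{0\}$, then by Theorem~\ref{thm:ess} the set $\sigma_\ess\cap\Lambda\setminus Z$ is dense in $\sigma_\ess\cap\Lambda$. This proves (a).

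As $z=\lambda+i\eta\to\lambda$, the operator $(\lambda-z)(T-z)^{-1}$ converges strongly to the projection onto $\ker(T-\lambda)$. An eigenvalue outside $\mathcal T$ is therefore a pole of $R$. Since $\X^*$ is dense, the projection has the same rank as the residue. This proves (b).

The functional $\langle f_{\mathbf e},v\rangle=\int_\Omega\mathbf e\cdot\nabla\bar v\,dx$ belongs to $\X^*$, and $U=\mathbf e\cdot x+2R(z)f_{\mathbf e}$. Hence (c) follows from the formula
$$\Pi(z)\mathbf e\cdot\mathbf e'=\frac2{z-1}\Big(\mathbf e\cdot\mathbf e'+\frac2{|\Omega|}\langle R(z)f_{\mathbf e},f_{\mathbf e'}\rangle\Big).$$

To prove (d), consider a point $\lambda$ at which the resolvents involved continue, and let $z=\lambda+i\eta$, $\eta\downarrow0$. Call a family $u(z)\in H^1$ \emph{outgoing} if $P(z)u(z)$ converges in $\X^*$, say to $f$. Then $u(z)$ converges in $\X$, and by \eqref{eq:cauchy}
$$\eta\|u(z)\|^2\to\mathfrak q_\lambda(f).$$
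Every $f\in\X^*$ arises in this way, from $u(z)=R(z)f$. We use the same terminology on cones, with $\kappa=1$.

Suppose first that $|\lambda|>b$. Since (E) implies (V), we may use the weights of case (V). Let $\chi_j$ be cut-off functions with disjoint supports, equal to $1$ near $x_j$ and supported in its chart. By \eqref{eq:compat}, \eqref{eq:comm} and Lemma~\ref{lem:embed}, the operators $P_1^{C_j}(z)\chi_j-\chi_jP(z)$ and $P(z)\chi_j-\chi_jP_1^{C_j}(z)$ are bounded from $\X$ to $\X^*$, and they are affine in $z$. So if $u$ is outgoing on $M$, then $\chi_ju$ is outgoing on $C_j$. If each $u_j$ is outgoing on $C_j$, then $\sum\chi_ju_j$ is outgoing on $M$. The weights are bounded below away from the vertices, and $|g-I|\lesssim w^{2\delta}$ near them. Therefore
$$\Big|\|u\|^2-\sum_j\|\chi_ju\|^2_{H^1(\R^3)}\Big|\lesssim\|u\|_\X^2,\qquad\Big|\big\|\sum_j\chi_ju_j\big\|^2-\sum_j\|u_j\|^2_{H^1(\R^3)}\Big|\lesssim\sum_j\|u_j\|_\X^2.$$
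Multiply by $\eta$ and let $\eta\to0$. We find that each of the forms $\mathfrak q_\lambda$ and $\bigoplus_j\mathfrak q_\lambda^{C_j}$ is the pull-back of the other under a linear map. They thus have the same rank. By Lemma~\ref{lem:spec}, $T$ and $\bigoplus_jT_1^{C_j}$ have the same multiplicity at almost every such $\lambda$.

It remains to compute the multiplicity of $T_1^{C_j}$. By Lemma~\ref{lem:base}(i) and the analytic Fredholm theorem in the variable $\xi^2$, each $\lambda$ with $b<|\lambda|<1$ belongs to the spectrum of $T_{\omega_j}(\xi)$ for only finitely many $\xi\ge0$, and then as an isolated eigenvalue of finite multiplicity. By Rellich's theorem \cite[Chapter~VII]{Kato}, these eigenvalues and their eigenprojections form locally analytic branches in $\xi$. None of the branches is constant. Hence, by Lemma~\ref{lem:fiber}, the multiplicity at almost every $\lambda$ is the number of crossings, $\sum_{\xi>0}\dim\ker(T_{\omega_j}(\xi)-\lambda)$.

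Finally, let $|\lambda|<b$ in case (E). Choose $x\in\Gamma\setminus V$ with $|1-\vartheta(x)/\pi|=b$, and let $A=A_{\vartheta(x)}$ and $W=A\times\R$. By Lemmas~\ref{lem:spec} and \ref{lem:fiber}, for almost every such $\lambda$ there is an outgoing family $u_0(z)$ on $A$ with $\eta\|u_0(z)\|^2\to1$. In the chart at $x$, put
$$u(z)=\zeta(y_3)\,(\chi u_0(z))(y_1,y_2),$$
where $\chi$ is a cut-off function equal to $1$ near $0$, and $\zeta\in C_c^\infty(\R)$ is arbitrary with small support. Then
$$\langle P_1^W(z)u,v\rangle=\int\zeta(y_3)\,\langle P_1^A(z)(\chi u_0),v(\cdot,y_3)\rangle\,dy_3+\int(s-z)\,\zeta'\chi u_0\,\overline{\partial_3v}\,dy.$$
By \eqref{eq:comm} and Lemma~\ref{lem:embed}, this functional converges in $\X^*$. By \eqref{eq:compat}, $u(z)$ is then outgoing on $M$, and as before $\eta\|u(z)\|^2\to\|\zeta\|^2_{L^2}$. So $\mathfrak q_\lambda$ has infinite rank.
\end{proof}

\section{A conical point with singular continuous spectrum}\label{sec:sc}
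Fix $0<\alpha<\pi/2$. In spherical coordinates $(r,\varphi,\theta)$, let $\omega=\{\varphi<\alpha\}$ and $C=C_\omega$, and put $t=-\log r$. Let $\Omega_0$ be a bounded solid of revolution which coincides with $C$ for $r<3$, and whose boundary is connected and smooth away from $0$. Fix $\psi\in C_c^\infty(0,\pi)$ with $\psi=1$ near $\alpha$. For a smooth real function $h$ with $\|h\|=\sup|h|+\sup|h'|$ small, define
\begin{equation}\label{eq:Phih}
\Phi_h(r,\varphi,\theta)=\big(r,\ \varphi+h(t)\psi(\varphi),\ \theta\big).
\end{equation}
This is a bi-Lipschitz map of $\R^3$. In the spherical frame, $G_h=\sqrt{\det g}\,g^{-1}$ is a smooth function of $(h(t),h'(t),\varphi)$, and $|G_h-I|\lesssim|h(t)|+|h'(t)|$.

When $h$ vanishes for $t\le0$, let $\Gamma_h=\partial\Phi_h(\Omega_0)$. We pull its operators $T$ and $P(z)$ back by $\Phi_h$, obtaining $T_h$ and
$$\langle P_h(z)u,v\rangle=\int(s-z)\,G_h\nabla u\cdot\nabla\bar v\,dx,\qquad u,v\in\dot H^1(\R^3),$$
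where $s$ is the sign function of $\Omega_0$. If $h$ and $h'$ tend to $0$ at infinity, then $\Gamma_h$ is generated by a $C^1$-curve, and $\Phi_h$ is a chart in which the domain is tangent to $C$.

\subsection{The circular cone}
The substitution $u=r^{-1/2}v$ identifies $\dot H^1(\R^3)$ with $H^1(\R_t\times S^2)$. The Fourier transform in $t$ then turns $P_0^C(\lambda)$ into the family $p(\lambda,\xi)=P^\omega_{\kappa(\xi)}(\lambda)$, which is polynomial in $\xi$.

Apart from $0$ and $\pm1$, the spectrum of $T_\omega(\xi)$ consists of one eigenvalue $F_n(\xi)$ for each Fourier mode $e^{in\theta}$. By \cite[Section~3.2]{HP18}, it is the Mellin--Fourier transform of the kernel of the double layer operator on the cone,
$$F_n(\xi)=\frac{\sin^2\alpha\cos\alpha}{2\pi}\int_\R\int_0^{2\pi}\frac{(1-\cos\theta)\,e^{i\xi\tau-in\theta}}{\big(2\cosh\tau-2+2\sin^2\alpha\,(1-\cos\theta)\big)^{3/2}}\,d\theta\,d\tau.$$
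This kernel is positive, even, integrable and exponentially decaying. Hence $F_0$ is even and holomorphic near $\R$, and $F_0''(0)<0$. Moreover, $|F_n(\xi)|<F_0(0)$ for $(n,\xi)\ne(0,0)$, and $F_n(\xi)\to0$ as $|n|+|\xi|\to\infty$.

There is thus an open interval $I_0\subset(0,1)$, just below $F_0(0)$, with the following property. For $\lambda\in I_0$ and real $\xi$, the operator $p(\lambda,\xi)$ fails to be invertible only at two points $\pm\xi_\lambda\ne0$. Its kernel there is spanned by a real function $\phi(\varphi)$, and $F_0'(\xi_\lambda)\ne0$. We have $\phi(\alpha)\ne0$, since otherwise $\phi$ would solve a coercive homogeneous Dirichlet problem on each side. Differentiating the eigenvalue equation gives
\begin{equation}\label{eq:gamma}
\gamma:=2\xi_\lambda\int_{S^2}(s-\lambda)\phi^2=F_0'(\xi_\lambda)\|\phi\|^2\ne0.
\end{equation}

\subsection{Absence of eigenvalues}
\begin{lem}\label{lem:noeig}
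There are a non-degenerate compact interval $I\subset I_0$ and $\varepsilon_0>0$ such that $T_h$ has no eigenvalue in $I$ whenever $h$ has compact support in $[0,\infty)$ and $\|h\|<\varepsilon_0$.
\end{lem}
\begin{proof}
Fix $\lambda_0\in I_0$. We first show that, for small $\delta$ and $\lambda$ near $\lambda_0$, the only poles of $p(\lambda,\xi)^{-1}$ in the strip $|\im\xi|\le\delta$ are $\pm\xi_\lambda$. Near $\pm\xi_{\lambda_0}$, the holomorphic family $T_\omega(\xi)$ has the simple isolated eigenvalue $F_0(\xi)$, and $F_0$ is injective there. For the remaining real $\xi$, the distance from $\lambda$ to the spectrum of $T_\omega(\xi)$ is bounded below. Replacing $\xi$ by $\xi+i\eta$ changes $p(\lambda,\xi)$ by $O(|\eta|)$ in the norms with parameter $\kappa(\xi)$. The claim follows. It also follows that the inverse is uniformly bounded in these norms outside the $\delta/2$-neighborhoods of the poles.

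Suppose now that $v\in H^1(\R\times S^2)$ and that $f=P_0^C(\lambda)v$ has compact support in $t$. Then $\hat f$ is entire, and $\hat v=p(\lambda,\cdot)^{-1}\hat f$ is meromorphic in the strip. Since $\hat v$ is square integrable on $\R$, the two real poles are removable. The Paley--Wiener theorem gives
\begin{equation}\label{eq:agmon}
\|e^{\delta t}v\|_{H^1}\lesssim\|e^{\delta t}f\|_{H^{-1}},
\end{equation}
uniformly for $\lambda$ near $\lambda_0$.

Apply Proposition~\ref{prop:mero} to $\Omega_0$ with this $\delta$, so that $w\simeq r$ for $r<1$. Choose $I$ near $\lambda_0$, avoiding $\mathcal T$ and the real poles. Then $P_0(\lambda+i0)^{-1}\colon\X^*\to\X$ is bounded uniformly for $\lambda\in I$, and $T_0$ has no eigenvalue in $I$.

Let $P_h(\lambda)u=0$, where $\lambda\in I$ and $u\in\dot H^1$. Then $P_0(\lambda)u=-Qu$, where $Q=P_h(\lambda)-P_0(\lambda)$, and $Qu$ has compact support in $0<r\le1$. Put $\Theta=\|r^{-\delta}\nabla u\|_{L^2(r<1)}$. As $\lambda$ is not an eigenvalue of $T_0$, we have $P_0(\lambda+i\eta)^{-1}P_0(\lambda)u\to u$ when $\eta\downarrow0$. Therefore
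$$\|u\|_\X\lesssim\|Qu\|_{\X^*}\lesssim\|h\|\,\Theta.$$
Let $\chi(r)$ equal $1$ for $r\le1$ and $0$ for $r\ge2$. Then $P_0^C(\lambda)(\chi u)=-Qu+[P_0(\lambda),\chi]u$ has compact support in $t$. So \eqref{eq:agmon} shows first that $\Theta<\infty$, and then that
$$\Theta\lesssim\|h\|\,\Theta+\|u\|_\X\lesssim\|h\|\,\Theta.$$
If $\|h\|$ is small, this forces $\Theta=0$, and hence $u=0$.
\end{proof}

\subsection{Spectral gaps}
Next we open a gap at a prescribed point. We use a Floquet decomposition in $t$, which was applied to dilation invariant boundaries in \cite{CHPV23}.

\begin{lem}\label{lem:gap}
Let $\lambda\in I_0$. For every sufficiently small $\varepsilon>0$ there is a compact interval $\Delta$, with $\lambda$ in its interior, having the following property. If $\|h\|<\varepsilon_0$, $h(t)=0$ for $t\le0$, and $h(t)=\varepsilon\cos(2\xi_\lambda t)$ for all large $t$, then $\sigma_\ess(T_h)\cap\Delta=\emptyset$.
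\end{lem}
\begin{proof}
Write $\xi=\xi_\lambda$ and $L=\pi/\xi$. Let $P^{\rm per}(\lambda)$ be defined as $P_h(\lambda)$, but for the infinite cone $C$ and with $h=\varepsilon\cos(2\xi t)$ on all of $\R$. We claim that it is invertible.

On the cylinder its coefficients are $L$-periodic. It is therefore the direct integral over $|\tau|\le\xi$ of operators $p_{\varepsilon,\tau}$, obtained by replacing $\partial_t$ with $\partial_t+i\tau$, which act on functions with $v(t+L)=-v(t)$. These depend smoothly on $(\varepsilon,\tau)$, and
$$p_{0,\tau}=\bigoplus_{k\in\mathbb Z}p\big(\lambda,\tau+(2k+1)\xi\big).$$
This operator is invertible for $\tau\ne0$. For $\tau=0$ it is Fredholm, with kernel spanned by $v_\pm=e^{\pm i\xi t}\phi$. For small $(\varepsilon,\tau)$, the operator $p_{\varepsilon,\tau}$ is invertible exactly when its Schur complement on this kernel is. Averaging over a period in $t$, and using \eqref{eq:gamma}, this complement is
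\begin{equation}\label{eq:schur}
\begin{pmatrix}\gamma\tau&\varepsilon a\\ \varepsilon\bar a&-\gamma\tau\end{pmatrix}+O(\varepsilon^2+\tau^2).
\end{equation}
There is no diagonal term of order $\varepsilon$, since $\cos(2\xi t)$ has mean zero.

To compute $a$, note that $G_h=I+\varepsilon G'+O(\varepsilon^2)$, where
$$G'=(\dive Y)I-DY-DY^{\mathsf T},\qquad Y=r\cos(2\xi t)\,\psi(\varphi)\,e_\varphi.$$
Let $u=r^{-1/2}v_-=r^{-1/2+i\xi}\phi$. Since $\bar v_+=v_-$,
$$a=\frac1L\int_{e^{-L}<r<1}(s-\lambda)\,G'\nabla u\cdot\nabla u\,dx,$$
with no complex conjugation. Off the surface of the cone $u$ is harmonic, and so
$$G'\nabla u\cdot\nabla u=\dive\big((\nabla u\cdot\nabla u)Y-2(Y\cdot\nabla u)\nabla u\big).$$
The vector field on the right is $r^{-2}$ times an $L$-periodic function of $t$. Its fluxes through the two spheres therefore cancel. On the cone its $e_\varphi$-component is $r\cos(2\xi t)\big((\partial_ru)^2-(r^{-1}\partial_\varphi u)^2\big)$. Adding the contributions from the two sides gives
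$$a=\pi\sin\alpha\,\Big(-2\big(-\tfrac12+i\xi\big)^2\phi(\alpha)^2+(1+\lambda)\phi'(\alpha-)^2+(1-\lambda)\phi'(\alpha+)^2\Big).$$
Thus $\im a=2\pi\xi\sin\alpha\,\phi(\alpha)^2\ne0$. The determinant of \eqref{eq:schur} is $-\gamma^2\tau^2-|a|^2\varepsilon^2+O((|\varepsilon|+|\tau|)^3)$, which is non-zero for small $(\varepsilon,\tau)\ne(0,0)$. So for small $\varepsilon>0$, $p_{\varepsilon,\tau}$ is invertible for all $|\tau|\le\xi$. By compactness the inverses are uniformly bounded, which proves the claim.

Choose $\Delta\subset(0,1)$ so that $P^{\rm per}(\lambda')$ is invertible for all $\lambda'\in\Delta$. Suppose that $u_n\to0$ weakly and $P_h(\lambda')u_n\to0$. Let $\chi$ be a cut-off function, equal to $1$ near the origin and supported where $h$ is periodic. The commutator of $P_h(\lambda')$ with $\chi$ is compact. Hence $P^{\rm per}(\lambda')(\chi u_n)\to0$, and so $\chi u_n\to0$. On the support of $1-\chi$, the surface $\Gamma_h$ coincides with a smooth closed surface, for which $P(\lambda')$ is Fredholm. Hence also $(1-\chi)u_n\to0$. By Weyl's criterion, $\lambda'\notin\sigma_\ess(T_h)$.
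\end{proof}

\subsection{The category argument}
\begin{thm}\label{thm:sc}
Let $0<\alpha<\pi/2$. There is a closed surface of revolution $\Gamma$, generated by a $C^1$-curve and smooth except at one conical point of opening angle $2\alpha$, such that $K^\Gamma$ has purely singular continuous spectrum in a non-degenerate interval $I\subset\sigma_\ess(K^\Gamma,\E)$.
\end{thm}
\begin{proof}
Let $I$ and $\varepsilon_0$ be as in Lemma~\ref{lem:noeig}. Let $\mathcal Z$ consist of the smooth real functions $h$ which vanish for $t\le0$, tend to zero at infinity together with all their derivatives, and satisfy $\|h\|<\varepsilon_0$. This is an open subset of a Fr\'echet space, and so a Baire space. The compactly supported functions are dense in it. By Theorem~\ref{thm:ess}, $I\subset\sigma_\ess(T_h)$ for every $h\in\mathcal Z$. We show that $\Gamma_h$ has the required property for generic $h\in\mathcal Z$.

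For $f\in(\dot H^1)^*$, let $\mu_{f,h}$ be the measure with Cauchy transform $\langle P_h(z)^{-1}f,f\rangle$. It is defined whenever $\|h\|<\varepsilon_0$ and $h=0$ for $t\le0$. Suppose that $h_n\to h$ and $h_n'\to h'$ pointwise within this class. Then $P_{h_n}(z)\to P_h(z)$ strongly, with uniformly bounded inverses, and so $\mu_{f,h_n}\to\mu_{f,h}$ weakly.

Fix $f$ and $\eta>0$. The set of $h\in\mathcal Z$ for which $\mu_{f,h}(\{\lambda\})<\eta$ for all $\lambda\in I$ is open, by weak convergence and compactness of $I$. It is dense by Lemma~\ref{lem:noeig}.

For a compact interval $\Delta$, say that $h$ has property $(\Delta,\eta)$ if there is an open set $O\subset\R$ with $|O|<\eta$ and $\mu_{f,h}(\Delta\setminus O)<\eta$. Since $\Delta\setminus O$ is compact, if $h$ has this property and $h_n\to h$ in the above sense, then so does $h_n$ for large $n$. In particular, the set of $h\in\mathcal Z$ with property $(I,\eta)$ is open. We claim that it is dense.

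Let $h_0\in\mathcal Z$ have compact support, and fix a neighborhood $\{h:\|h-h_0\|_{C^l}<\varepsilon\}\subset\mathcal Z$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. By Lemma~\ref{lem:gap} and compactness, $I$ is covered by intervals $\Delta_1,\dots,\Delta_n$ associated with cosines $k_1,\dots,k_n$. We choose their amplitudes so small that each of the perturbations below has $C^l$-norm less than $\varepsilon/2$.

Suppose that $h_{i-1}$ has compact support and has property $(\Delta_j,\eta/n)$ for all $j<i$. If $t_i$ is sufficiently far to the right of its support, then
$$\tilde h=h_{i-1}+\chi(\cdot-t_i)k_i$$
retains these properties. By Lemma~\ref{lem:gap}, $T_{\tilde h}$ has finite spectrum in $\Delta_i$, so $\tilde h$ also has property $(\Delta_i,\eta/n)$. For sufficiently large $t_i'$, the compactly supported function $h_i=\tilde h-\chi(\cdot-t_i')k_i$ retains all $i$ properties. The $n$ perturbations have disjoint supports. Hence $h_n$ lies in the given neighborhood, and it has property $(I,\eta)$. This proves the claim.

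Now let $f$ run through a countable dense set, and let $\eta=1,\frac12,\frac13,\dots$. By Baire's theorem, there is $h\in\mathcal Z$ which lies in all the open dense sets just found. For this $h$, each $\mu_{f,h}$ is singular on $I$ and has no atoms there. By density, $T_h$ has neither eigenvalues nor absolutely continuous spectrum in $I$. Since $I\subset\sigma_\ess(T_h)$, the surface $\Gamma=\Gamma_h$ has the stated property.
\end{proof}

\end{document}
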